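\documentclass[12pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\F{{\mathbb F}}
\newcommand\cO{{\mathscr O}}
\newcommand\cB{{\mathscr B}}
\newcommand\cS{{\mathscr S}}
\newcommand\cN{{\mathscr N}}
\newcommand\wh{\widehat}
\newcommand\ol{\overline}
\newcommand\PSL{\mathrm{PSL}}
\newcommand\Frac{\operatorname{Frac}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Characterizing surface groups and hyperbolic\\ $3$-manifold groups
via homology groups of coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}
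\maketitle

\begin{abstract}
Let $\Pi$ be the fundamental group of a closed orientable surface of genus at least two. We prove
that a finitely generated residually finite group with the same finite quotients as $\Pi$ is
isomorphic to $\Pi$. The proof starts from the Reidemeister pairing given by the intersection forms
of finite coverings, and shows that it yields a Poincar\'e duality over the discrete group ring.

The argument also applies to kernels of maps onto $\Z$ which are not known to be finitely generated.
As an application, the fundamental group of every closed hyperbolic $3$-manifold is determined by its
finite quotients among all finitely generated residually finite groups. So is every cocompact lattice
in $\PSL_2(\R)$ or $\PSL_2(\C)$.
\end{abstract}

\section{Introduction}
Boggi and Zalesskii \cite{BZ} showed that the intersection forms of the finite coverings of a surface
detect whether two curves cross. They assembled these forms into a Reidemeister pairing with values
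in a completed group ring. In their work the discrete surface group, embedded in its completion, is
part of the data. Whether the discrete group can itself be recovered from its finite quotients is a case
of the following well-known conjecture (see \cite{Reid}):
\begin{itemize}
\item[$\star$]{\it Let $\Gamma$ be a cocompact lattice in $\PSL_2(\R)$ or $\PSL_2(\C)$. A finitely
generated residually finite group $G$ with the same finite quotients as $\Gamma$ is isomorphic to
$\Gamma$.}
\end{itemize}
The difficulty is that $G$ comes with no geometry, and is not even assumed to be finitely presented.

Bridson, McReynolds, Reid and Spitler \cite{BMRS,BMRS2} proved $\star$ for certain arithmetic
lattices, among them the group of the Weeks manifold and some triangle groups. Other results
restrict $G$. For Fuchsian $\Gamma$, the statement holds when $G$ is a lattice in a connected Lie group
\cite{BCR}. For surface groups, it holds when $G$ is a limit group \cite{Wilton}, and when $G$ has
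cohomological dimension two and vanishing second $L^2$-Betti number \cite{JM}. In dimension three,
following work of Wilton and Zalesskii \cite{WZ} and of Liu \cite{Liu}, the case in which $G$ is also a
lattice was settled in recent preprints of Xu \cite{Xu} and Hou \cite{Hou}.

In this paper we prove $\star$. We do not consider lattices with cusps.

In Section~\ref{char}, we state a characterization of surface groups by the homology of their solvable
coverings, and its consequences. In Section~\ref{tower}, we attach a division ring to the tower of
these coverings. Its elements which are Laurent polynomials on every covering turn out to lie in the
group ring. The idea of comparing two opposite Laurent expansions along such a tower comes from
Kielak's work on virtual fibring \cite{Kielak}. Jaikin-Zapirain \cite{J} first showed that groups with the
finite quotients of a surface group have such towers.

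In Section~\ref{pairing}, we show that the Reidemeister pairing is defined over this division ring, and we
extract from it a projective resolution of length two. This proves the characterization.

In Section~\ref{lattices}, we show that $G$ inherits the fibrations of a hyperbolic $3$-manifold with the
same finite quotients. So $G$ is virtually the group of a closed hyperbolic $3$-manifold. The results of
Xu and Hou are used only after this point, to identify the manifold.

\section{Characterization of surface groups}\label{char}
Let $\Pi$ be the fundamental group of a closed orientable surface of genus $g\geq 2$. We write $\wh G$
for the profinite completion of a group $G$. Two finitely generated groups have the same finite
quotients if and only if their profinite completions are isomorphic.

For any group $N$, put
$$N_0=N,\qquad N_{i+1}=[N_i,N_i]\,N_i^{(i+2)!}.$$
These subgroups are characteristic, and every homomorphism from $N$ to a finite solvable group kills
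one of them.

\begin{definition}
The group $N$ \emph{has the homology tower of $\Pi$} if every $N_i$ has finitely generated
abelianization and the profinite groups $\varprojlim N/N_i$ and $\varprojlim\Pi/\Pi_i$ are isomorphic.
\end{definition}

The main result is the following. It does not assume that $N$ is finitely generated.

\begin{theorem}\label{main}
Let $N$ be a group which has the homology tower of $\Pi$ and satisfies $\bigcap_iN_i=1$. Suppose that
$N$ is generated by finitely many orbits of an automorphism $\tau$. Then $N\cong\Pi$.
\end{theorem}

For $\tau=\mathrm{id}$, this says that $\Pi$ is determined by its finite solvable quotients among finitely
generated residually (finite solvable) groups. A general $\tau$ is needed for fibrations.

\begin{corollary}\label{fibre}
Let $G$ be finitely generated and residually finite, and let $\varphi\colon G\to\Z$ be an epimorphism.
If the kernel of $\wh\varphi\colon\wh G\to\wh\Z$ is isomorphic to $\wh\Pi$, then $\ker\varphi\cong\Pi$.
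\end{corollary}

\begin{proof}
Put $N=\ker\varphi$, choose $t$ with $\varphi(t)=1$, and let $\tau$ be conjugation by $t$. Then $N$ is
generated by finitely many $\tau$-orbits and is dense in $\cN=\ker\wh\varphi$. Identify $\cN$ with
$\wh\Pi$, and let $\cN_i$ be the closure of $\Pi_i$.

Suppose that $N_i=N\cap\cN_i$, which is true for $i=0$. Then $N_i\langle t\rangle$ has finite index in
$G$. So $W=N_i^{\rm ab}$ is a finitely generated $\Z[t^{\pm1}]$-module, and the inverse limit of its
finite quotient modules is $\cN_i^{\rm ab}\cong\wh\Z^m$ for some $m$. Such a module is residually finite.
Hence $W$ is torsion free and $W/\ell W\cong\F_\ell^m$ for all primes $\ell$. By generic freeness, $W$
has rank $m$. Therefore $W\otimes\Z_{(\ell)}$ is free of rank $m$ for all $\ell$, and the characteristic
polynomials of $t^{\pm1}$ have integer coefficients. It follows that $W$ is a finitely generated group
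with completion $\cN_i^{\rm ab}$, and that $N_{i+1}=N\cap\cN_{i+1}$.

By induction, Theorem~\ref{main} applies to $N/\bigcap N_i$, which is thus isomorphic to $\Pi$. The
characteristic finite quotients of this group are $\tau$-invariant, so the epimorphism $N\to\Pi$ extends to
an epimorphism $\cN\to\wh\Pi$. Finitely generated profinite groups are Hopfian, so this map is injective.
\end{proof}

Applying the corollary to the projection $G\times\Z\to\Z$, we obtain:

\begin{corollary}\label{surface}
A finitely generated residually finite group $G$ with $\wh G\cong\wh\Pi$ is isomorphic to $\Pi$.
\end{corollary}

In Section~\ref{lattices}, we deduce statement $\star$ in the following form.

\begin{theorem}\label{rigid}
Let $\Gamma$ be a cocompact lattice in $\PSL_2(\R)$ or in $\mathrm{Isom}(\mathbb H^3)$. A finitely
generated residually finite group $G$ with $\wh G\cong\wh\Gamma$ is isomorphic to $\Gamma$.
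\end{theorem}

\section{The division ring of the tower of coverings}\label{tower}
In this section and the next, $N$ and $\tau$ are as in Theorem~\ref{main}. We identify $\varprojlim N/N_i$
and $\varprojlim\Pi/\Pi_i$ with a single profinite group $P$. Fix an epimorphism $\chi\colon N\to\Z$, with
kernel $L$, and an element $s$ with $\chi(s)=1$. Put $k=\F_2$ and $R=k[N]$, and let $I$ be the kernel of
the augmentation $\varepsilon\colon R\to k$. We keep minus signs for legibility.

Let $K_j=[N_j,N_j]$ and $A_j=N_j/K_j$. The group $A_j$ is finitely generated and has the same finite
quotients as $H_1(\Pi_j;\Z)$, so it is free abelian. Since $K_j\subset N_{j+1}$, the group $K_j/K_{j+1}$
embeds in $A_{j+1}$. Hence $N/K_j$ is poly-$\Z$, the group $N$ is torsion free, and $R_j=k[N/K_j]$ is a
domain. It is a finite module over the central subring $Z_j=k[A_j]^N$, which is a normal affine domain.
Thus $Q_j=R_j\otimes_{Z_j}\Frac Z_j$ is a division ring. We say that a computation in $Q_j$ takes place
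\emph{at level $j$}.

\begin{lemma}\label{levels}
A square matrix over $R$ which is invertible at level $j$ is invertible at level $j+1$.
\end{lemma}

\begin{proof}
A transversal of $N_{j+1}$ is a basis of $R_{j+1}$ over $k[A_{j+1}]$, and also of $R_j$ over the
commutative domain $k[N_{j+1}/K_j]$. In these bases, the determinant of the matrix at level $j+1$ maps to
its determinant at level $j$. The latter is non-zero.
\end{proof}

The next construction is an instance of Cohn's theory of specializations; compare \cite{J2}.

\begin{definition}
Let $\cO_i\subset\prod_{j\geq i}Q_j$ consist of the sequences $x=(x^{(j)})$ obtained by evaluating
$uA^{-1}v$ at each level. Here $A$ is a square matrix over $R$ which is invertible at level $i$, and $u$
and $v$ are a row and a column over $R$.
\end{definition}

Block triangular matrices show that $\cO_i$ is a ring. If $x^{(i)}\neq0$, then
$\left(\begin{smallmatrix}A&v\\u&0\end{smallmatrix}\right)$ is invertible at level $i$, so $x$ is a unit of
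$\cO_i$. Therefore $\cO_i$ is a local ring with residue ring $Q_i$, and forgetting the first term embeds it
in $\cO_{i+1}$. The union $D=\bigcup\cO_i$ is a division ring. It contains $R$, because $\bigcap K_j=1$.
Both $\tau$ and the anti-involution induced by $x\mapsto x^{-1}$ on $N$ act on every $\cO_i$.

Each element of $Q_j$ has two skew Laurent expansions, one in powers of $s$ and one in powers of
$s^{-1}$. Their coefficients lie in the division subring generated by $L$. The following theorem is proved in
the appendix.

\begin{theorem}\label{laurent}
Let $x\in D$.
\begin{enumerate}
\item For $t=s$ and for $t=s^{-1}$, there are $x_d\in D$, $d\geq d_0$, such that for all large $j$ all the
$x_d$ lie in $\cO_j$ and $\sum_dx_d^{(j)}t^d$ is the Laurent expansion of $x^{(j)}$ in powers of $t$.
\item If $x^{(j)}\in R_j$ for all large $j$, then $x\in R$.
\end{enumerate}
\end{theorem}

A \emph{left derivation} is a map $y$ on $N$ with $y(xx')=y(x)+x\,y(x')$. A \emph{right derivation} is a
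map $y'$ with $y'(bb')=y'(b)\,b'+y'(b')$. They correspond to left and right linear maps on $I$, via
$x-1\mapsto y(x)$. The automorphism $\tau$ is used only in the next proposition.

\begin{proposition}\label{rank}
There are $i_0$ and elements $b_0=s,b_1,\dots,b_r$ of $N$, with $r\leq2g-2$, such that
$\cO_{i_0}\otimes_RI$ is a free $\cO_{i_0}$-module on the elements $b_l-1$.
\end{proposition}

\begin{proof}
The space $D\otimes_RI$ is a finitely generated module over the principal ideal domain $D[t^{\pm1};\tau]$,
with $t$ acting by $\tau$. Suppose that its dimension over $D$ exceeds $2g-1$. Then it has a quotient
module of finite dimension $m\geq2g$. Indeed, either it is finite dimensional, or it has a free summand,
which we may divide by $(t-1)^{2g}$.

Choose a basis of this quotient among the elements $b-1$, and let $c(x)\in D^m$ be the coordinates of
$x-1$. Then $c$ is a left derivation, and $c(\tau x)=\tau(c(x))\Theta$ for an invertible matrix $\Theta$.
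So the values of $c$ lie in the ring generated by $R$ and the $\tau$-orbits of finitely many elements of
some $\cO_j$, $j\geq1$. At level $j$, they lie in $R_j[1/\tau^af: a\in\Z]$ for some non-zero $f\in Z_j$.

Let $q$ be a large power of $2$. The finite group $A_j/(q-\tau)A_j$ has odd order, and the support of $f$
injects into it. So it has a character $\xi$ with values in $\ol\F_2^{\,\times}$ such that $\xi(f)\neq0$. As
$\xi\circ\tau=\xi^q$, we have $\xi(\tau^af)\neq0$ for all $a$. Let $V$ be the representation of $N$ induced
from the character $\xi$ of $N_j$, over a finite field. The elements $\tau^af$ act on $V$ by non-zero scalars.
Hence $c$ provides a space of derivations $N\to V$ of dimension $m\dim V$.

On the other hand, derivations with values in $V$ factor through a finite solvable quotient. So they are
the same for $N$ and for $\Pi$, and they form a space of dimension
$$(2g-1)\dim V+\dim H^2(\Pi;V)\leq(2g-1)\dim V+1.$$
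Since $\dim V\geq2$, this is a contradiction.

Thus $D\otimes_RI$ has a basis $b_0-1,\dots,b_r-1$ with $r\leq2g-2$, and we may take $b_0=s$. Let $x$ range
over the elements $\tau^{\pm1}b_l$ and over a finite set whose $\tau$-orbits generate $N$. The finitely many
relations expressing $x-1$ in the basis hold in $\cO_{i_0}\otimes_RI$ for some $i_0$. The span of the $b_l-1$
in this module is then $\tau$-invariant, and so is everything.
\end{proof}

\section{A discrete Reidemeister pairing}\label{pairing}
We first need a fundamental class. By the five-term exact sequence, the image of $H_2(N;k)$ in
$H_2(N/N_i;k)$ is the kernel of the transgression to $H_1(N_i;k)_N$, which depends only on $P$. So this
image is spanned by the image of the fundamental class $[\Pi]$. It is non-zero for $i\geq1$, because the cup
product on $H^1(\Pi;k)$ is non-zero. Hence there is a cycle
$$z=\sum_\nu\,[a_\nu|a'_\nu]$$
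in the bar complex of $N$ with the same image as $[\Pi]$ in every $H_2(N/N_i;k)$.

For a right derivation $y'$ and a left derivation $y$ with values in the same ring, put
$$\langle y',y\rangle=\sum_\nu y'(a_\nu)\,y(a'_\nu).$$
This is the cup product evaluated on $z$. It vanishes if either derivation is principal. Let
$s^*\colon N\to k$ be the homomorphism Poincar\'e dual to $s$, so that $\langle\chi,s^*\rangle=\chi(s)=1$ in $k$.
Put $\sigma=(s-1)^{-1}\in D$.

We now construct the Reidemeister pairing over $D$. On a surface, it counts the crossings between lifts
of two loops, each continued to infinity along translates of the axis of $s$. The elements $n_{xb}$ below
play the role of Turaev's homotopy intersection form \cite{Turaev}.

\begin{proposition}\label{eta}
There is a map $\eta\colon N\times N\to D$, which is a left derivation in the first variable and a right
derivation in the second, with the following property. For every finite set $\cS\subset N$ containing $s$
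and every $j\geq i_0$, there are elements $n_{xb}\in R_j$, for $x,b\in\cS$, such that
$\varepsilon(n_{xs})=s^*(x)$ and
\begin{equation}\label{four}
\eta(x,b)^{(j)}=n_{xb}-(x-1)\,\sigma\,n_{sb}-n_{xs}\,\sigma\,(b-1)+(x-1)\,\sigma\,n_{ss}\,\sigma\,(b-1).
\end{equation}
\end{proposition}

\begin{proof}
Call a derivation \emph{normalized} if it vanishes at $s$. Proposition~\ref{rank} gives a row $c$ of $r$
normalized left derivations $N\to\cO_{i_0}$, dual to $b_1,\dots,b_r$. They form a basis of the normalized left
derivations with values in any ring to which $\cO_{i_0}$ maps. Applying the anti-involution to $c(x^{-1})$
gives a column $c'$ with the same property for right derivations. Let $J=\langle c',c\rangle$, an $r\times r$
matrix. We will see that $J$ is invertible at level $i_0$, hence over $\cO_{i_0}$, and we put
$$\eta(x,b)=c(x)\,J^{-1}c'(b).$$
Then $y=\eta(\,\cdot\,,b)$ is the only normalized left derivation such that
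\begin{equation}\label{dual}
\langle y',y\rangle=y'(b)\quad\text{for all normalized right derivations }y'.
\end{equation}

\emph{Comparison with $\Pi$.} Fix $j\geq i_0$ and a maximal ideal $\mathfrak m$ of $Z_j$. Let $\wh Z$ and
$\Lambda$ be the $\mathfrak m$-adic completions of $Z_j$ and $R_j$. The ring $\wh Z$ is a domain, since $Z_j$
is normal and affine. So $Q=\Lambda\otimes_{\wh Z}\Frac\wh Z$ is a finite dimensional algebra containing
$\Lambda$ and $Q_j$. The ring $\Lambda$ is profinite, and $N\to\Lambda^\times$ extends continuously to $P$.

A derivation $\Pi\to Q$ has values in $\Lambda$ after multiplication by a non-zero element of $\wh Z$. It
therefore extends continuously to $P$, and restricts to $N$. This defines an injective linear map from
derivations of $\Pi$ to derivations of $N$. The source has dimension at least $(2g-1)\dim Q$, since $\Pi$ has
$2g$ generators and one relator. The target has dimension $(r+1)\dim Q\leq(2g-1)\dim Q$. So the map is
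bijective, for left and for right derivations. By the choice of $z$, it identifies $\langle\ ,\ \rangle$ with the
cup product of $\Pi$.

\emph{Duality.} Use the cellular complex of the standard presentation of $\Pi$. Cap product with $[\Pi]$ has a
chain homotopy inverse, whose component of degree one is a $2g\times2g$ matrix $\mathbf n$ over $k[\Pi]$. If
$\zeta\in Q^{2g}$ is a $1$-cycle, then $\mathbf n\zeta$ lists the values on the generators of a left derivation
$y$ such that $\langle y',y\rangle=y'(\zeta)$ for all right derivations $y'$.

For $x\in P$, choose a row $[x]$ and a column $[x]'$ of left and right Fox derivatives, with entries in $k[[P]]$.
They express the value of a continuous derivation at $x$ in terms of its values on the generators of $\Pi$. Put
$\hat n_{xb}=[x]\,\mathbf n\,[b]'\in\Lambda$. The vector $\zeta_b=[b]'-[s]'\sigma(b-1)$ is a cycle, and a
normalized $y'$ takes the value $y'(b)$ on it. Its dual derivation is
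$$y_b(x)=\hat n_{xb}-\hat n_{xs}\,\sigma\,(b-1).$$
Hence the normalized derivation $x\mapsto y_b(x)-(x-1)\sigma\,y_b(s)$ satisfies \eqref{dual}. In particular,
every vector $c'(b)$ lies in the image of $J$ over $Q$. These vectors include the unit vectors, so $J$ is
invertible over $Q$, and therefore over $Q_j$. By uniqueness, \eqref{four} holds in $Q$ with $\hat n$ in place of
$n$. Duality with trivial coefficients gives $\varepsilon([x]\,\mathbf n\,[s]')=s^*(x)$.

\emph{Descent.} The conditions on $(n_{xb})$ ask that a given vector lie in the image of a $Z_j$-linear map
$R_j^{\cS\times\cS}\to Q_j^{\cS\times\cS}\oplus k^{\cS}$. We have shown that this is so after tensoring with the
completion of $Z_j$ at any maximal ideal. By faithful flatness, it is so over $Z_j$.
\end{proof}

Let $\cB$ be the $R$-bimodule of all series $\sum_{d\in\Z}x_ds^d$ with $x_d\in k[L]$. It contains the rings
$R_+=k[L]((s))$ and $R_-=k[L]((s^{-1}))$, and
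$$R_++R_-=\cB,\qquad R_+\cap R_-=R.$$
Define $\cB_j$ in the same way, using $L/K_j$. Let $\sigma_\pm\in R_\pm$ be the two expansions of $\sigma$. Their
difference is $\varpi=\sigma_--\sigma_+=\sum_{d\in\Z}s^d$.

By \eqref{four}, the Laurent coefficients of $\eta(x,b)^{(j)}$ lie in $k[L/K_j]$. By Theorem~\ref{laurent}, the
two expansions of $\eta$ are therefore maps
$$\eta_\pm\colon N\times N\to R_\pm,$$
and they are derivations in each variable. Put $\Delta=\eta_+-\eta_-$.

\begin{proposition}\label{split}
There are a right derivation $E\colon N\to\cB$ and a left derivation $E'\colon N\to\cB$ such that
\begin{equation}\label{sum}
\Delta(x,b)=(x-1)\,E(b)+E'(x)\,(b-1).
\end{equation}
Moreover, on any finite subset of $N$, the image of $E'$ in $k[[s^{\pm1}]]$ under $L\to1$ has the form
$x\mapsto s^*(x)\varpi+(x-1)m$, for some $m\in k[[s^{\pm1}]]$.
\end{proposition}

\begin{proof}
Choose $u,v\in L$ with linearly independent images in $A_0=\Z^{2g}$. The group $\Z^2$ acts on $N$ and on each
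$N/K_j$ by $h\mapsto u^ahv^{a'}$. These actions are free and preserve $\chi$. Distinct orbits in $N$ remain
distinct in $N/K_j$ for large $j$, because the exponents $a,a'$ can be read in $A_0$. The same holds for each
factor of $\Z^2$.

An element of $R$ lies in $(u-1)R+R(v-1)$ if and only if its coefficients sum to zero on every orbit. So this
condition can be tested in the rings $R_j$, and the same is true for $(u-1)R$ and $R(v-1)$. Working degree by
degree, we get the corresponding tests for $\cB$. Also, left multiplication by $u-1$ and right multiplication by
$v-1$ are injective on $\cB$ and on $\cB_j$.

Let $\cS$ be a finite set containing $s,u,v$, and let $j$ be large. By \eqref{four}, equation \eqref{sum} holds
in $\cB_j$ for $x,b\in\cS$, with $E$ and $E'$ replaced by
$$E_j(b)=\varpi\,n_{sb}+(\sigma_+n_{ss}\sigma_+-\sigma_-n_{ss}\sigma_-)(b-1),\qquad E'_j(x)=n_{xs}\,\varpi.$$
The first test now gives $e,e'\in\cB$ with $\Delta(u,v)=(u-1)e+e'(v-1)$. In $\cB_j$ we have
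$$(u-1)(E_j(v)-e)+(E'_j(u)-e')(v-1)=0.$$
Each homogeneous part of $\cB_j$ is a free $k[\Z^2]$-module, so its Koszul complex is exact. Hence there is
$m\in\cB_j$ with $E_j(v)-e=m(v-1)$ and $E'_j(u)-e'=-(u-1)m$. Replace $E_j(b)$ by $E_j(b)-m(b-1)$, and $E'_j(x)$
by $E'_j(x)+(x-1)m$. This preserves \eqref{sum}, and now
$$(u-1)E_j(b)=\Delta(u,b)-e'(b-1),\qquad E'_j(x)(v-1)=\Delta(x,v)-(x-1)e.$$

The right-hand sides come from $\cB$ and do not depend on $\cS$ or $j$. By the other two tests, these equations
have unique solutions $E(b)$ and $E'(x)$ in $\cB$. The solutions are derivations because the right-hand sides are.
On $\cS$ they reduce to $E_j$ and $E'_j$ for all large $j$, which proves \eqref{sum}. The last assertion follows
from $E'_j(x)=n_{xs}\varpi+(x-1)m$ and $s\varpi=\varpi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For any function $y$ from $N$ to a left $R$-module, put
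$$\Omega(y)=\sum_\nu(a_\nu-1)\,y(a'_\nu).$$
If $y$ is a derivation, then $\Omega(y)=\sum_\nu\bigl(y(a_\nu a'_\nu)-y(a_\nu)-y(a'_\nu)\bigr)=0$, since $z$ is a
cycle. Choose functions $E'_\pm\colon N\to R_\pm$ with $E'=E'_+-E'_-$. Then
$$\rho=\Omega(E'_+)=\Omega(E'_-)$$
lies in $R_+\cap R_-=R$.

We claim that $\varepsilon(\rho)=1$. By Proposition~\ref{split}, the image of $E'_+$ in $k((s))$ agrees on the
elements $a'_\nu$ with the sum of three functions: $x\mapsto s^*(x)/(1-s)$, a principal derivation, and a function
with values in $k[s^{\pm1}]$. The second contributes nothing to $\Omega$, and the third contributes a multiple of
$s-1$. The first contributes a Laurent polynomial whose value at $s=1$ is
$\sum_\nu\chi(a_\nu)s^*(a'_\nu)=\langle\chi,s^*\rangle=1$. This proves the claim.

Regard $E$ and $\eta_\pm(x,\,\cdot\,)$ as right linear maps on $I$, and consider the right $R$-module
$$\tilde I=\{(a,w_+,w_-)\in I\oplus R_+\oplus R_-\ :\ E(a)=w_+-w_-\}.$$
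It fits into an exact sequence
\begin{equation}\label{res}
0\longrightarrow R\longrightarrow\tilde I\longrightarrow R\longrightarrow k\longrightarrow0,
\end{equation}
with maps $w\mapsto(0,w,w)$ and $(a,w_+,w_-)\mapsto a$. For $x\in N$, put
$$f_x(a,w_+,w_-)=\eta_\pm(x,a)-(x-1)w_\pm-E'_\pm(x)\,a.$$
By \eqref{sum}, both signs give the same result. So $f_x$ is a right linear map $\tilde I\to R$. As functions of
$x$, the first two terms are derivations. Applying $\Omega$ therefore gives
$\sum_\nu(a_\nu-1)f_{a'_\nu}=-\rho a$, that is,
$$a=(1-\rho)\,a-\sum_\nu(a_\nu-1)\,f_{a'_\nu}(a,w_+,w_-).$$

The elements $1-\rho$ and $a_\nu-1$ lie in $I$. So the projection $\tilde I\to I$ factors through a finitely
generated free module. Lifting, we get an endomorphism of $\tilde I$ which factors through this free module and
differs from the identity by a map to $R\subset\tilde I$. Hence the identity of $\tilde I$ factors through a
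finitely generated free module. Thus \eqref{res} is a resolution by finitely generated projective modules.

The restriction of $f_x$ to $R$ is multiplication by $1-x$. So $H^2(N;R)$ is a quotient of $R/I=k$. It is not zero,
for otherwise $R\to\tilde I$ would split and $H_2(N;k)$ would vanish.

Bowditch \cite{Bowditch} proved that a group $N$ of type $\mathrm{FP}_2$ over a field $k$, such that $H^2(N;k[N])$
has a one-dimensional invariant subspace, is virtually the group of a closed aspherical surface. Our $N$ is torsion
free, so it is itself such a group \cite{Kerckhoff}. Its abelianization is $\Z^{2g}$, so $N\cong\Pi$.
\end{proof}

\section{Distinguishing cocompact lattices}\label{lattices}
To apply Corollary~\ref{fibre}, we must show that a fibration of a $3$-manifold gives an integral class on the
unknown group. When both groups come from hyperbolic $3$-manifolds, this is Liu's regularity theorem \cite{Liu},
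refined by Hanany \cite{Hanany}. We follow Liu in using twisted zeta functions. Since only one of our groups has a
Thurston norm, we replace the rest of his argument by Lemma~\ref{hyper} of the appendix.

\begin{theorem}\label{regular}
Let $M$ be a closed orientable hyperbolic $3$-manifold fibring over the circle, and let
$\psi\colon\Gamma=\pi_1(M)\to\Z$ be the induced epimorphism. Let $G$ be a finitely generated group, with an
identification $\wh G=\wh\Gamma$. Then there is an epimorphism $\varphi\colon G\to\Z$ with
$\ker\wh\varphi=\ker\wh\psi$.
\end{theorem}

\begin{proof}
Let $H$ and $H'$ be the torsion-free abelianizations of $\Gamma$ and $G$, so that $\wh H=\wh H'$. We may assume
that their rank $b$ is at least two. Put $\mathbb A=\wh\Z\otimes\Q$. Call $v\in H$ \emph{shared} if
$v\in\mathbb A^\times v'$ for some $v'\in H'$. We show that the class of every closed orbit $\gamma$ of the
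suspension flow of the pseudo-Anosov monodromy $\mu$ is shared.

Let $\alpha$ be a representation over $\ol\Q$ of a finite quotient of $\Gamma$. Let $F_i$ be the matrix over
$\ol\Q[H]$ by which $\mu$ acts on the $i$-chains of the fibre, twisted by $\alpha$. Its entries have $\psi$-degree
one. The Reidemeister torsion of $M$ is $\zeta=\prod_i\det(1-F_i)^{(-1)^{i+1}}$, and the twisted Lefschetz formula
\cite{Jiang} reads
$$\log\zeta=\sum_{n\geq1}\frac1n\sum_{x\in\mathrm{Fix}(\mu^n)}\mathrm{ind}(x)\,\mathrm{tr}\,\alpha(\gamma_x)\,[\gamma_x].$$
Here $\gamma_x$ is the orbit of $x$ followed for time $n$, and $[\gamma_x]\in H$ is its class.

For a pseudo-Anosov map, the indices are non-zero, and distinct closed orbits are not freely homotopic. The group
$\Gamma$ is conjugacy separable \cite{Agol,HWZ}. So the finitely many orbits of period $\psi(\gamma)$ are pairwise
non-conjugate in some finite quotient. Since characters span the class functions, we can choose $\alpha$ so that the
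coefficient of $[\gamma]$ in $\log\zeta$ is non-zero. Normalize each irreducible factor $f$ of the numerator or
denominator of $\zeta$ so that its part of lowest $\psi$-degree is $1$. Then $[\gamma]$ occurs in $\log f$ for one of
these factors, and so lies in the lattice spanned by the exponents of $f$.

Let $T$ and $T'$ be the character tori of $H$ and $H'$. Let $X\subset T$ be the set of $\xi$ such that the
derivations of $\Gamma$ in $\alpha\otimes\xi$ form a space of dimension greater than $\dim\alpha$. Define
$X'\subset T'$ in the same way for $G$. Both sets are Zariski closed. For all but finitely many $\xi$, the groups
$H^0$ and $H^3$ of $M$ with coefficients in $\alpha\otimes\xi$ vanish. Since $M$ has Euler characteristic zero, such
a $\xi$ lies in $X$ exactly when the twisted complex is not acyclic. Hence $X\neq T$. Moreover $X$ contains
$\{f=0\}$, because the torsion is a unit wherever the complex is acyclic.

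If $\xi$ takes values in the $p$-adic units, then $\xi$ and all derivations in $\alpha\otimes\xi$ extend
continuously to the profinite completion. So $X$ and $X'$ have the same points over the $p$-adic integers, in the
sense of Lemma~\ref{hyper}. That lemma shows that $[\gamma]$ is shared.

The classes of closed orbits span a dense set of rays in the cone dual to the fibred cone \cite{Fried}. This cone has
non-empty interior, because the Thurston norm of $M$ is non-degenerate. So there are shared classes $v_0,\dots,v_b$
in general position. Write $v_i=\lambda_iv_i'$ with $\lambda_i\in\mathbb A^\times$ and $v'_i\in H'$. We have
$v_0=\sum_{i\geq1}q_iv_i$ with non-zero $q_i\in\Q$. Comparing with the expression of $v'_0$ in the basis
$v_1',\dots,v_b'$ shows that all $\lambda_i/\lambda_0$ are rational. Thus $H\otimes\Q=\lambda_0(H'\otimes\Q)$, and
$\psi$ is an $\mathbb A^\times$-multiple of a primitive class $\varphi$ on $G$.
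\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
Identify $\wh G$ with $\wh\Gamma$. For a normal subgroup $\Gamma_0$ of finite index, put $G_0=G\cap\wh\Gamma_0$.
Then $\wh G_0=\wh\Gamma_0$ and $G/G_0=\Gamma/\Gamma_0$.

Suppose first that $\Gamma$ is Fuchsian, and take $\Gamma_0$ to be a surface group. By Corollary~\ref{surface}, $G_0$
is a surface group. The group $\Gamma/\Gamma_0$ acts faithfully on $\wh\Gamma_0^{\,\rm ab}$ and trivially on
$H^2(\wh\Gamma_0;\F_3)$. So $G/G_0$ embeds in the group of orientation-preserving mapping classes of $G_0$. By Nielsen
realization \cite{Kerckhoff}, $G$ is a cocompact Fuchsian group. Fuchsian groups with isomorphic profinite completions
are isomorphic \cite{BCR}.

Now let $\Gamma<\mathrm{Isom}(\mathbb H^3)$. By Agol's theorem \cite{Agol}, we may take $\Gamma_0=\pi_1(M)$ with $M$
closed, orientable and fibred. The kernel of $\wh\psi$ is the profinite completion of the fibre group $\Pi$. By
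Theorem~\ref{regular} and Corollary~\ref{fibre}, $G_0\cong\Pi\rtimes\Z$. So $G_0$ is the group of a surface bundle
$M'$. It is orientable, because the monodromy acts trivially on $H^2(\wh\Pi;\F_3)$. It is hyperbolic, because
hyperbolicity of a closed orientable aspherical $3$-manifold is detected by the profinite completion \cite{WZ}.

We now use the following theorem (see \cite{Xu} and \cite[Corollary~10.4]{Hou}): an isomorphism between the profinite
completions of the groups of two closed orientable hyperbolic $3$-manifolds is induced, up to an inner automorphism,
by an isomorphism of the discrete groups. After conjugating $G$ in $\wh\Gamma$, we may therefore assume that
$G_0=\Gamma_0$.

Every element of $G$ has the form $\gamma x$, with $\gamma\in\Gamma$ and with $x\in\wh\Gamma_0$ normalizing
$\Gamma_0$. By conjugacy separability, $x$ preserves every conjugacy class of $\Gamma_0$. Such an automorphism of a
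torsion-free hyperbolic group is inner \cite{MO}. The centre of $\wh\Gamma_0$ is trivial \cite{WZ}, so $x\in\Gamma_0$.
Hence $G\subset\Gamma$. Both groups contain $\Gamma_0$ with the same index, so $G=\Gamma$.
\end{proof}

\appendix
\section{Appendix on rational series and character tori}
We prove here Theorem~\ref{laurent} and the lemma used in Theorem~\ref{regular}. The first proof is an induction on the
complexity of rational expressions, a method due to Hughes and to Dicks, Herbera and S\'anchez \cite{DHS}.

\begin{proof}[Proof of Theorem~\ref{laurent}]
Refine the chain $N\supset L\supset K_0\supset K_1\supset\cdots$ to a chain
$N=H_0\supset H_1=L\supset H_2\supset\cdots$ in which $H_{n+1}$ is normal in $H_n$ and $H_n/H_{n+1}$ is infinite cyclic.
Let $t_n\in H_n$ generate this quotient, with $t_0=s$. Let $D_n$ be the division subring of $D$ generated by $H_n$.

An \emph{expression over $H_n$} is built from elements of $H_n$ by sums, products and inverses, in such a way that no
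subexpression has value zero. Every non-zero element of $D_n$ is the value of one. We give expressions ordinal weights:
$$w(h)=1,\quad w(e+f)=w(e)\oplus w(f),\quad w(ef)=w(e)\otimes w(f),\quad w(e^{-1})=\omega^{\omega^{w(e)}}.$$
Here $\oplus$ and $\otimes$ are the natural sum and product of ordinals. They are distributive and strictly increasing on
non-zero ordinals, and the ordinals below $\omega^{\omega^a}$ are closed under both. Let $o_n(x)$ be the least weight of an
expression over $H_n$ with value $x$, and put $o_n(0)=0$. Note that $o_{n+1}$ is invariant under conjugation by $t_n$.

Let $t=t_n^{\pm1}$, and let $e$ be an expression over $H_n$ with value $x$. We claim:
\begin{itemize}
\item[(a)] $x$ has an expansion $\sum x_dt^d$ as in part 1 of the theorem, with $x_d\in D_{n+1}$;
\item[(b)] the natural sum of $o_{n+1}(x_d)$ over any finite set of degrees $d$ is at most $w(e)$;
\item[(c)] if some subexpression of $e$, possibly $e$ itself, has at least two non-zero coefficients, then
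$o_{n+1}(x_d)<w(e)$ for all $d$.
\end{itemize}
We use induction on $e$. For elements of $H_n$ the claims are clear. For sums and products, (a) is clear, and (b) follows
from distributivity.

Let $e=f^{-1}$. The lowest non-zero coefficient of $f$ is a unit of $\cO_j$ for large $j$. The coefficients of $e$ are
polynomials in conjugates of its inverse and of the coefficients of $f$. This gives (a). If $f$ has only one non-zero
coefficient, so does $e$, and (b) is clear. Otherwise, by (b) for $f$, all coefficients of $f$ have complexity less than
$w(f)$. The coefficients of $e$, and their finite natural sums, then stay below $\omega^{\omega^{w(f)}}$.

If $x$ has two non-zero coefficients, (c) follows from (b). Otherwise its only coefficient is, up to conjugations by powers
of $t$, a sum of two coefficients, a product of two lowest coefficients, or the inverse of a single coefficient. So (c)
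follows from the inductive hypothesis and strict monotonicity. This proves the claims, and with them part 1.

For part 2, we show that $x\in D_n$ lies in $k[H_n]$ whenever $x^{(j)}\in k[H_n/K_j]$ for all large $j$. We use induction on
$o_n(x)$, for all $n$ at once. Let $e$ be an expression of least weight for $x\neq0$. If $e$ contains no sum, then $x\in H_n$.
Otherwise an innermost sum has value $h+h'$, with $h\neq h'$ in $H_n$.

Suppose that every subexpression of $e$ has just one non-zero coefficient. Then $x=x't_n^d$, where $x'$ has an expression of the
same shape over $H_{n+1}$, and we replace $x$ by $x'$. This changes $h^{-1}h'$ only by conjugation. Since $h^{-1}h'\notin K_j$
for some $j$, the replacement can be repeated only finitely often. So we may assume that (c) applies.

The expansions of $x$ in $t_n$ and in $t_n^{-1}$ agree at all large levels, since $x^{(j)}$ is a Laurent polynomial. So they
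coincide, and $x$ is a finite sum $\sum x_dt_n^d$. Each $x_d$ satisfies the hypothesis for $H_{n+1}$ and has smaller complexity.
Hence $x\in k[H_n]$.
\end{proof}

Let $H$ and $H'$ be lattices with an identification $\wh H=\wh H'$, and let $T$ and $T'$ be their character tori. For a prime
$p$, fix an embedding $\ol\Q\subset\ol\Q_p$, and let $O$ be the ring of integers of $\ol\Q_p$. Characters $H\to O^\times$ extend
continuously to $\wh H$, so we get a group isomorphism $\theta\colon T(O)\to T'(O)$. Near the identity,
$\theta=\exp\circ B\circ\log$ for an invertible matrix $B$ over $\Z_p$. In particular, $\theta$ is a local analytic isomorphism.

\begin{lemma}\label{hyper}
Let $X\subsetneq T$ and $X'\subset T'$ be closed subvarieties over $\ol\Q$ such that $\theta(X(O))=X'(O)$ for every $p$. Let
$f\in\ol\Q[H]$ be irreducible, with $V=\{f=0\}\subset X$. Let $H_f$ be the smallest direct summand of $H$ containing the
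differences of the exponents of $f$. Then every $v\in H_f$ lies in $\mathbb A^\times v'$ for some $v'\in H'$.
\end{lemma}

\begin{proof}
The annihilator $S$ of $H_f$ is the identity component of the stabilizer of $V$. For large $p$, the set $V(O)$ is non-empty.
It is then Zariski dense in $V$, as is every $p$-adic neighbourhood in $V$.

Choose $x\in V(O)$ at which $X$ is smooth. Then $X'$ is smooth of codimension one at $\theta(x)$. Let $V'$ be its component
through this point, and $S'$ the identity component of the stabilizer of $V'$. The Zariski closure $S_1$ of the divisible group
$\theta(S(O))$ is a subtorus. For $y\in V$ near $x$, the coset $\theta(y)S_1$ lies in $X'$, and hence in $V'$. So $S_1\subset S'$.
By symmetry, $\theta(S(O))=S'(O)$. On torsion points, this says that $\wh H_f$ is the completion of a direct summand $H'_f$ of
$H'$. If $H_f$ has rank one, we are done.

Otherwise, we divide $T$ and $V$ by $S$, and $T'$ and $V'$ by $S'$, and keep the same names. Now $V$ and $V'$ have finite
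stabilizers, and $V$ is not a coset of a subtorus. Let $y_i$ and $y'_i$ be coordinates on the tori.

\emph{The matrix $B$ is rational.} The Gauss map of $V$ sends a smooth point to its tangent hyperplane
$\sum a_i\,d\log y_i=0$. It is generically finite. Indeed, if a fibre contains a curve, taking residues at a point at infinity
of this curve gives a relation $\sum a_im_i=0$ with $0\neq m\in\Z^{\dim T}$. If this happened for the general fibre, a single
$m$ would serve, since $\ol\Q_p$ is uncountable. Then $V$ would be invariant under a one-parameter subgroup. The same argument
applies to $V'$.

The map $\theta$ intertwines the two Gauss maps, through the linear map $B$. So, near a general point of $V$, its graph is an open
piece of an irreducible variety $W\subset V\times V'$ of the same dimension as $V$. On $W$ we have
$d\log y'_l=\sum_iB_{li}\,d\log y_i$. Taking residues along a prime divisor $Y$ of a normal compactification of $W$ gives
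$$\mathrm{ord}_Y(y'_l)=\sum_iB_{li}\,\mathrm{ord}_Y(y_i).$$
The integer vectors $(\mathrm{ord}_Y(y_i))_i$ span $\Q^{\dim T}$, because no non-trivial monomial is constant on $V$. Hence $B$ is
rational.

\emph{The matrix $B$ describes $\theta$ everywhere.} Choose $m\geq1$ with $mB$ integral, and let $\beta\colon T\to T'$ be the
isogeny defined by $mB$. The homomorphism $\delta(y)=\theta(y)^m\beta(y)^{-1}$ is locally constant. For $y\in V(O)$, it follows that
the hypersurface $\delta(y)\beta(V)$, pulled back to the original torus, lies in the image of $X'$ under the $m$-th power map. This
image is a proper subvariety, and $\beta(V)$ has finite stabilizer. So $\delta(V(O))$ is finite.

Since $V$ is not a coset, multiplication $V^2\to T$ is dominant. Hence every fibre of $V^4\to T$ contains a point where this map is
smooth. This remains true modulo all large $p$. By Hensel's lemma, every element of $T(O)$ is then a product of four elements of
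$V(O)$. So $\delta$ has finite image, and it is trivial because $T(O)$ is divisible. On torsion points, the equality $\theta^m=\beta$
gives $mH'_f\subset H_f$. Thus $H'_f\otimes\Q=H_f\otimes\Q$, which proves the lemma.
\end{proof}

\end{document}
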